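\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The Hodge numbers of Calabi--Yau threefolds fibered in abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective Calabi--Yau threefold fibered in abelian surfaces. Engel, Filipazzi, Greer, Mauri and Svaldi showed that such threefolds are birationally bounded, so that their Hodge numbers take finitely many values. We determine the optimal bounds: $h^{1,1}(X)\le 272$ and $h^{2,1}(X)\le 19$. Nothing is assumed about the polarization, the singular fibers, or the existence of a section. Both values are attained by smooth models of fiber products of rational elliptic surfaces.
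\end{abstract}

\maketitle

\section*{Introduction}

A basic problem in the classification of Calabi--Yau threefolds is to find out how large their Hodge numbers can be. For hypersurfaces in toric varieties the answer is $491$, by the enumeration of Kreuzer and Skarke \cite{KS}. Beyond explicit constructions, the natural class to consider is that of fibered threefolds. The general fiber is then an elliptic curve, a $K3$ surface or an abelian surface (see Oguiso \cite{Ogu}).

Finiteness theorems are available in all three cases. For elliptic fibrations they are due to Gross \cite{Gro} and to Filipazzi--Hacon--Svaldi \cite{FHS}. In the presence of a section, Taylor \cite{Tay} derived the optimal bound $h^{2,1}\le 491$ by methods of F-theory. For fibrations in surfaces, birational boundedness is a theorem of Engel--Filipazzi--Greer--Mauri--Svaldi \cite{EFGMS}. It implies that the Hodge numbers are bounded, but does not say by what.

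This paper concerns fibrations in abelian surfaces. The best known examples are Schoen's fiber products of rational elliptic surfaces \cite{Sch}. Others, such as the Horrocks--Mumford quintics and the threefolds of Gross--Popescu \cite{GP}, have fibers with non-principal polarizations. A Calabi--Yau threefold $X$ has such a fibration as soon as it contains one abelian surface $Z$. Indeed, $Z$ has trivial normal bundle and $H^1(\cO_X)=0$, so $|Z|$ is a base point free pencil. Our result is the following.

\begin{mainthm}
(Cf. Theorems \ref{thm11} and \ref{thm21}, and Proposition \ref{propex}.) Let $X$ be a Calabi--Yau threefold containing an abelian surface. Then
\[
h^{1,1}(X)\le 272\qquad\text{and}\qquad h^{2,1}(X)\le 19,
\]
and each of these bounds is attained.
\end{mainthm}

The model for the proof is a rational elliptic surface. There the Euler numbers of the singular fibers add up to $12$, and Kodaira's list tells how many components each fiber has. For abelian surfaces two difficulties appear. The analogue of the first statement must hold for all polarizations at once. Also, the generic fiber is only a torsor, and its smooth minimal models are not unique. We deal with both by expressing everything in terms of the integral monodromy. The argument has three parts.

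\subsection*{The height inequality}
In Sections \ref{secmon} and \ref{secheight} we attach a number $\delta_p\ge0$ to the monodromy around each point $p$ of the base, and prove that $\sum_p\delta_p\le 24$. For principal polarizations, the lower bound for the height that we use is known: see Autissier \cite{Aut} and, for a sharper identity, de Jong--Shokrieh \cite{dJS}. We pass to arbitrary polarizations by Zarhin's trick \cite{Zar}. In general this worsens the constants. However, after a suitable isogeny nothing is lost at the degenerations of toric rank one, which are the ones that matter for sharpness. A related estimate, for the number of singular fibers of a Lagrangian fibration over a line, is used by Fu--Wang--Zheng \cite{FWZ} to bound $b_2$ of hyper-K\"ahler manifolds.

\subsection*{Counting components}
In Section \ref{secneron} we show that the triviality of $K_X$ forces every fiber component of multiplicity $N$ to appear in the N\'eron model after a base change of degree $N$. The behavior of N\'eron models under tame base change is well understood (Edixhoven \cite{Edi}, Halle--Nicaise \cite{HN}), and we obtain a bound for the number of components without classifying the fibers.

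\subsection*{The global estimates}
Section \ref{sec11} combines the two inequalities to bound $h^{1,1}$. The critical case is a fiber with the monodromy of $II^*\times I_9$, which can have $270$ components. The bound on $h^{2,1}$ is proved in Section \ref{sec21}, using the height inequality and the local Torelli theorem. Section \ref{secex} gives the extremal examples.

\subsection*{A remaining question}
We do not determine which pairs $(h^{1,1},h^{2,1})$ occur. In particular, we do not know whether every threefold with $h^{1,1}=272$ in our class is birational to a fiber product.

\subsection*{Notation and conventions}
A Calabi--Yau threefold is a smooth connected complex projective threefold $X$ with $\omega_X\cong\cO_X$ and $H^1(\cO_X)=0$. Then $H^2(\cO_X)=0$, $b_2=h^{1,1}$ and $b_3=2h^{2,1}+2$. We fix a nonzero $3$-form $\Omega$ and a morphism $f:X\to\bP^1$ whose general fiber is an abelian surface.

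Let $j:U\hookrightarrow\bP^1$ be a dense affine open set over which $f$ is smooth, and put $R^k=R^kf_*\bQ|_U$. The generic fiber of $f$ is a torsor under an abelian surface $A$. We write $H$ for the first integral homology of a smooth fiber, viewed also as a variation of Hodge structure on $U$, and $\psi$ for a primitive polarization of $H$. The local systems $H_\bQ$, $R^1$ and $R^3$ are isomorphic, and $R^2\cong\bigwedge^2H_\bQ$. We put $\rho=\dim H^0(U,R^2)$.

For $p\in\bP^1$, we denote by $\gamma_p$ the local monodromy on $H$, by $r_p$ the rank of $\gamma_p-1$, and by $c_p$ the number of irreducible components of $f^{-1}(p)$. The index $p$ is dropped when the point is fixed. The fractional part of $x$ is $\{x\}$.

\section{Monodromy invariants of the singular fibers}\label{secmon}

In this section we record the restrictions that the Calabi--Yau condition places on the local monodromy, and reduce the bound on $h^{1,1}$ to a sum of local terms.

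\subsection{The exponents}
Let $t$ be a local coordinate at $p$. Let $\nu$ be the logarithm of the unipotent part of $\gamma$, and put $Y=\nu(H_\bQ)$. Then $\nu^2=0$ and $\ker\nu=Y^\perp$. For a suitable sign, $\pm\psi(x,\nu x)$ is positive definite on $H_\bQ/Y^\perp$. We call it the \emph{monodromy form}.

Choose $m$ such that $A$ has semiabelian reduction after the base change $t=s^m$. The automorphism $s\mapsto e^{2\pi i/m}s$ acts on the resulting N\'eron model. The invariant $1$-forms of this model have a basis of eigenvectors $\eta_1,\eta_2$, with eigenvalues $e^{2\pi i\alpha_1},e^{2\pi i\alpha_2}$, where $\alpha_1,\alpha_2\in[0,1)$. We call $\alpha_1,\alpha_2$ the \emph{exponents} at $p$, and put
\[
\alpha=\alpha_p=\alpha_1+\alpha_2 .
\]
The eigenvalues of $\gamma$ are $e^{\pm2\pi i\alpha_1},e^{\pm2\pi i\alpha_2}$. The semiabelian special fiber has toric rank $\dim Y$, and the exponents belonging to its torus give the eigenvalues of $\gamma$ on $Y$.

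The N\'eron model of $A$ itself is the fixed locus in the Weil restriction of the model above \cite{Edi}. Its Lie algebra is therefore obtained by taking invariants, and its invariant $1$-forms have the basis
\begin{equation}\label{eqneronforms}
s^{-m\alpha_1}\eta_1,\quad s^{-m\alpha_2}\eta_2 .
\end{equation}

Let $\lambda$ be the stable height of $A$. This is the degree of the Hodge bundle on a cover of $\bP^1$ over which $A$ is everywhere semiabelian, divided by the degree of the cover.

\begin{prop}\label{propalpha}
We have $\alpha_p<1$ for all $p$, and $\lambda+\sum_p\alpha_p=2$. The bundle of invariant $1$-forms of the N\'eron model of $A$ is $\cO_{\bP^1}(1)^{\oplus2}$.
\end{prop}

\begin{proof}
By \cite[Theorem 2.6]{Kol1}, $R^if_*\omega_{X/\bP^1}$ is the upper canonical extension of the Hodge bundle $\mathcal H^{2,i}$. Its local sections are those which acquire a pole of order less than $m$ on the semiabelian model. For $i=0$ this extension has degree $\lambda+\sum\{\alpha_p\}$. For $i=1$, the Lefschetz isomorphism $\mathcal H^{1,0}\cong\mathcal H^{2,1}$ identifies it with the bundle with local basis \eqref{eqneronforms}, of degree $\lambda+\sum\alpha_p$.

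On the other hand $\omega_{X/\bP^1}=f^*\cO(2)$, so $f_*\omega_{X/\bP^1}=\cO(2)$. Since $H^1(\cO_X)=H^2(\cO_X)=0$, the rank two bundle $R^1f_*\cO_X$ has no cohomology. Hence $R^1f_*\omega_{X/\bP^1}=\cO(1)^{\oplus2}$. Both degrees are therefore $2$.
\end{proof}

\subsection{The five types}

\begin{lemma}\label{letypes}
Every point $p$ has one of the following types.
\begin{itemize}
\item[$(0)$] $Y=0$. Here $\alpha\le\frac56$ or $\alpha=\frac{11}{12}$. If $0<\alpha<\frac12$, the exponents are, up to order,
\begin{equation}\label{eqsmall}
\textstyle(\frac16,0),\ (\frac14,0),\ (\frac13,0),\ (\frac16,\frac16),\ (\frac16,\frac14)\ \text{ or }\ (\frac1{10},\frac3{10}).
\end{equation}
\item[$(1^+)$] $\dim Y=1$ and $\gamma|_Y=1$. The exponents are $(\alpha,0)$, with $\alpha\in\{0,\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56\}$.
\item[$(1^-)$] $\dim Y=1$ and $\gamma|_Y=-1$. The exponents are $(\alpha-\frac12,\frac12)$, with $\alpha\in\{\frac12,\frac23,\frac34,\frac56\}$.
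\item[$(2^+)$] $\dim Y=2$ and $\gamma$ is unipotent.
\item[$(2^-)$] $\dim Y=2$ and $\gamma|_Y$ is a reflection, with fixed line $Y^+$. The exponents are $(0,\frac12)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use $\alpha<1$ throughout. If $Y=0$, either each exponent has denominator dividing $4$ or $6$, or the characteristic polynomial of $\gamma$ is cyclotomic of degree $4$. In the second case the exponents are $\frac15(1,2)$, $\frac15(1,3)$, $\frac18(1,3)$, $\frac18(1,5)$, $\frac1{10}(1,3)$, $\frac1{10}(1,7)$, $\frac1{12}(1,5)$ or $\frac1{12}(1,7)$. If $\dim Y=1$, one exponent comes from an automorphism of an elliptic curve and the other from an automorphism of $\mathbb G_m$. If $\dim Y=2$, then $\gamma|_Y$ is a rational matrix of finite order. It is not a nontrivial rotation, since that would give $\alpha=1$.
\end{proof}

Let $V\subset H_\bQ$ be a sum of primary components of $\gamma$, and put $Y'=\nu(V)$. The form $\psi$ is nondegenerate on $V$, and $\nu$ induces an isomorphism
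\[
H_\bQ/Y'^\perp=V/(V\cap\ker\nu)\longrightarrow Y'.
\]

\begin{definition}
The \emph{length} $\len_H(Y')$ is the absolute value of the determinant of this isomorphism, with respect to the lattices $H/(H\cap Y'^\perp)$ and $H\cap Y'$. It is $1$ if $Y'=0$. We put
\[
n=\len_H(Y)\ \text{ in types }(1^\pm),\qquad D=\len_H(Y)\ \text{ in types }(2^\pm),\qquad b=\len_H(Y^+)\ \text{ in type }(2^-).
\]
\end{definition}

Lengths are positive rational numbers, and they are integers if $\gamma$ is unipotent. In type $(1^+)$ with $\alpha=\frac16$ or $\frac56$, the characteristic polynomial is $(x^2-x+1)(x-1)^2$. Its two factors generate the unit ideal of $\bZ[x]$. So there is a $\gamma$-invariant splitting
\begin{equation}\label{eqsplit}
H=H_1\oplus H_2,
\end{equation}
where $\gamma$ has order $6$ on $H_1$ and is unipotent on $H_2$. Thus $n$ is an integer in this case too.

\subsection{The Picard number}
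We put $e_p=c_p-1+r_p$.

\begin{prop}\label{proppicard}
We have $\rho\le4$, $\sum_pr_p\ge8$, and
\[
h^{1,1}(X)\le\rho-7+\sum_pe_p .
\]
\end{prop}

\begin{proof}
By the global invariant cycle theorem \cite{Del}, $R^1$ has no invariants, and the invariants of $R^2$ have type $(1,1)$. Hence $\rho\le4$. There are exact sequences of mixed Hodge structures
\begin{equation}\label{eqleray}
0\to H^1(U,R^{k-1})\to H^k(f^{-1}(U),\bQ)\to H^0(U,R^k)\to0,
\end{equation}
and the weight $k$ part of the first term is $H^1(\bP^1,j_*R^{k-1})$ \cite{Zuc}. The Euler--Poincar\'e formula gives $\dim H^1(\bP^1,j_*R^1)=\sum r_p-8$. So the image of $H^2(X,\bQ)$ in $H^2(f^{-1}(U),\bQ)$ has dimension at most $\rho+\sum r_p-8$. The kernel is spanned by components of fibers, and has dimension at most $1+\sum(c_p-1)$.
\end{proof}

\section{A height inequality independent of the polarization}\label{secheight}

We define $\delta_p=12\alpha_p+\ell_p$, where
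\[
\ell_p=\begin{cases}
0&\text{in type }(0),\\
n&\text{in types }(1^\pm),\\
\sqrt{5D/2}&\text{in type }(2^+),\\
\max\bigl(\sqrt{5D/2},\,5b/6\bigr)&\text{in type }(2^-).
\end{cases}
\]
The purpose of this section is to prove the following.

\begin{theorem}\label{thmheight}
We have $\sum_p\ell_p\le12\lambda$. Equivalently, $\sum_p\delta_p\le24$.
\end{theorem}

The two statements are equivalent by Proposition \ref{propalpha}.

\subsection{Principal polarizations}
For a positive definite quadratic form $B$ on $\bZ^k$, put
\[
I(B)=\int_{\bR^k/\bZ^k}\ \min_{z\in\bZ^k}B(x+z)\,dx .
\]
For the standard form, $I=k/12$. Comparing the Voronoi cell with a ball of the same volume gives, for even $k$,
\begin{equation}\label{eqball}
I(B)\ge\frac{k}{k+2}\cdot\frac{((k/2)!)^{2/k}}{\pi}\,(\det B)^{1/k}.
\end{equation}
The next lemma is a function field version of an inequality in \cite{Aut,dJS}. We include a direct proof.

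\begin{lemma}\label{leprincipal}
Let $\bH$ be a principally polarized variation of Hodge structure of weight one on $U$, with stable height $\lambda(\bH)$. Let $B_p$ be its monodromy form at $p$, on the lattice $\bH/(\bH\cap\ker\nu)$. Then $\lambda(\bH)\ge\sum_pI(B_p)$.
\end{lemma}

\begin{proof}
Let $2g$ be the rank of $\bH$ and fix an even integer $m$. Choose a cover $C\to\bP^1$ on which the local monodromies are unipotent and the global monodromy lies in Igusa's group $\Gamma(m^2,2m^2)$. Passing to $C$ multiplies both sides of the inequality by the degree of the cover. For $a,a'\in\frac1m\bZ^g$ consider
\[
\theta[a,a'](\tau)=\sum_{z\in\bZ^g}\exp\bigl(\pi i\,(z+a)^t\tau(z+a)+2\pi i\,(z+a)^ta'\bigr).
\]
Its square defines a section of the determinant of the Hodge bundle over the preimage of $U$. A change of symplectic basis permutes these $m^{2g}$ sections up to nonzero constants \cite[Chapter V]{Igu}.

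Let $q\in C$ be a boundary point, with local coordinate $s$ and monodromy form $B_q$. In an adapted symplectic basis,
\[
\tau=\frac{\log s}{2\pi i}\begin{pmatrix}B_q&0\\0&0\end{pmatrix}+(\text{holomorphic}),
\]
and the normalized differentials trivialize the extended Hodge bundle. Hence $\theta[a,a']^2$ vanishes at $q$ to order at least $\min_zB_q(z+a)$, where $B_q$ is extended by zero.

If one of our sections is not identically zero, the sum over $q$ of these minima is at most the degree of the Hodge bundle. The sections which vanish identically give $m$-torsion points on the theta divisor of a fixed fiber, so their proportion tends to $0$ as $m\to\infty$. Average over the remaining sections, divide by the degree of the cover, and let $m\to\infty$. The averages of the minima converge to the integrals $I(B_p)$.
\end{proof}

\subsection{Arbitrary polarizations}
Duals of lattices in $H_\bQ$ are taken with respect to $\psi$. Note that $H^\vee\cap Y'$ is dual to $H/(H\cap Y'^\perp)$. Taking transposes shows that $\len_{H^\vee}(Y')=\len_H(Y')$.

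\begin{lemma}\label{lesquarefree}
There is a monodromy invariant lattice $H'\supset H$ on which $\psi$ has type $(1,d')$ with $d'$ squarefree, and such that $\len_{H'}(Y')\ge\len_H(Y')$ for all $p$ and $Y'$.
\end{lemma}

\begin{proof}
Let $(1,d)$ be the type of $\psi$, and write $d=k^2d'$ with $d'$ squarefree. Write $H=P_1\oplus P_2$ as an orthogonal sum of planes on which $\psi$ has types $1$ and $d$. Put
\[
H'=P_1\oplus\tfrac1kP_2=H+\tfrac dkH^\vee .
\]
The second expression shows that $H'$ is invariant. Multiplication by $d/k$ induces an isomorphism $H^\vee/H'^\vee\to H'/H$. It therefore embeds $(H^\vee\cap Y')/(H'^\vee\cap Y')$ into $(H'\cap Y')/(H\cap Y')$. Hence
\[
\frac{\len_{H'}(Y')}{\len_H(Y')}=\frac{[H'\cap Y':H\cap Y']}{[H^\vee\cap Y':H'^\vee\cap Y']}\ge1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmheight}]
The stable height depends only on $H_\bQ$. By Lemma \ref{lesquarefree} we may therefore assume, for this proof, that $\psi$ has type $(1,d)$ with $d$ squarefree. By the four squares theorem there is an integral $4\times4$ matrix $Q$ with $Q^tQ=(d-1)\cdot\mathrm{id}$. Following Zarhin, put
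\[
\bH=\{(x+Qy,\,y)\ :\ x\in H^4,\ y\in(H^\vee)^4\}\subset H_\bQ^8 .
\]
The form $\psi^{\oplus8}$ is integral on $\bH$ because $dH^\vee\subset H$, and comparing covolumes shows that it is unimodular. So $\bH$ is a principally polarized variation of stable height $8\lambda$. By Lemma \ref{leprincipal}, it suffices to prove
\begin{equation}\label{eqlocalheight}
\tfrac32I(B_p)\ge\ell_p .
\end{equation}

As a local system, $\bH$ is isomorphic to $H^4\oplus(H^\vee)^4$. Hence $\len_\bH(Y'^8)=\len_H(Y')^8$. Since $\bH$ is unimodular, this length is the determinant of the monodromy form on $\bH/(\bH\cap(Y'^8)^\perp)$.

\emph{Types $(1^\pm)$.} Let $v$ generate $H\cap Y$, and write $\psi(H,v)=c\bZ$ with $c>0$. Then $c$ divides $d$, and $\psi(H^\vee,v)=\bZ$. The monodromy form on $H_\bQ$ is $\frac nc\psi(\,\cdot\,,v)^2$. Thus $B_p$ is the following form on $\bZ^4\oplus\bZ^4$:
\[
\frac nc\bigl(|cx+Qy|^2+|y|^2\bigr)=n\Bigl(c|x|^2+2\,x\cdot Qy+\frac dc|y|^2\Bigr).
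\]
The form in the last parentheses is integral and positive definite. It is unimodular, since $\det B_p=n^8$. It is odd, since $c$ and $d/c$ are not both even. An odd positive definite unimodular lattice of rank $8$ is the standard one. So $I(B_p)=8n/12$, and \eqref{eqlocalheight} is an equality.

\emph{Types $(2^\pm)$.} Here $B_p$ has rank $16$ and determinant $D^8$. By \eqref{eqball},
\[
\tfrac32I(B_p)\ge\frac{4\,(8!)^{1/8}}{3\pi}\sqrt D>1.59\sqrt D>\sqrt{5D/2}.
\]
In type $(2^-)$ the two eigenspaces of $\gamma$ are orthogonal for $B_p$. The orthogonal projection of the lattice to the invariant eigenspace has rank $8$ and determinant $b^8$. Projection does not increase distances, and it maps Haar measure to Haar measure. So \eqref{eqball} also gives
\[
\tfrac32I(B_p)\ge\frac{6\cdot24^{1/4}}{5\pi}\,b>0.84\,b>\tfrac56b.\qedhere
\]
\end{proof}

\section{Components of the fibers and N\'eron models}\label{secneron}

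We now fix $p$ and bound $c_p$ in terms of $\gamma$. For $N\ge1$, let $\Phi_N$ be the torsion subgroup of $H/(\gamma^N-1)H$, and let $o_N$ be the number of orbits of $\gamma$ on $\Phi_N$. Put
\[
\cN=\{N\ge1\ :\ \lfloor N\alpha_1\rfloor+\lfloor N\alpha_2\rfloor=N-1\}.
\]
Every $N\in\cN$ satisfies $N\le1/(1-\alpha)$.

\subsection{The general bound}

\begin{theorem}\label{thmcomp}
The multiplicity of every component of $f^{-1}(p)$ belongs to $\cN$, and there are at most $o_N$ components of multiplicity $N$. In particular $c_p\le\sum_{N\in\cN}o_N$.
\end{theorem}

\begin{proof}
Let $F$ be a component of multiplicity $N$. Put $t=s^N$ and $K_N=\bC((s))$. Let $\mathcal V$ be the smooth locus over $\bC[[s]]$ of the normalization of $X\times_{\bP^1}\operatorname{Spec}\bC[[s]]$. At a general point of $F$ there are analytic coordinates $y,z_1,z_2$ with $t=y^N$. There the normalization consists of the branches $s=\zeta y$, $\zeta^N=1$. So the special fiber of $\mathcal V$ has a component $F'$ dominating $F$, and the relative $2$-form $\Omega/ds$ has neither a zero nor a pole along $F'$.

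By Hensel's lemma the torsor $X_{K_N}$ has a rational point. It therefore has a N\'eron model $\mathcal X$, which is a trivial torsor under the N\'eron model of $A_{K_N}$. Let $\omega$ generate the invariant relative $2$-forms on $\mathcal X$.

We compare $\omega$ with $\Omega/ds$. By the proof of Proposition \ref{propalpha}, $\Omega/dt$ is a unit times the exterior product of the two forms \eqref{eqneronforms}. The exponents of $A_{K_N}$ are $\{N\alpha_1\}$ and $\{N\alpha_2\}$. Applying \eqref{eqneronforms} over $K_N$, and using $dt=Ns^{N-1}ds$, we find
\[
\Omega/ds=(\text{unit})\cdot s^k\,\omega,\qquad k=N-1-\lfloor N\alpha_1\rfloor-\lfloor N\alpha_2\rfloor .
\]
Since $\alpha_1+\alpha_2<1$, we have $k\ge0$.

The N\'eron mapping property gives a morphism $\mathcal V\to\mathcal X$ which is the identity on generic fibers. The pullback of $\omega$ is regular, while $\Omega/ds$ does not vanish along $F'$. Hence $k=0$, that is, $N\in\cN$. Moreover the morphism is \'etale at the generic point of $F'$. Being birational, it is a local isomorphism there.

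Thus the valuation of $\bC(X)$ defined by $F$ is the restriction of the valuation defined by a component of the special fiber of $\mathcal X$. Components which are conjugate under the Galois group $\mu_N$ have the same restriction. So the number of possible $F$ is at most the number of $\mu_N$-orbits on the set $\Pi$ of components of this special fiber.

The set $\Pi$ is a torsor under the component group of $A_{K_N}$, compatibly with the Galois actions. This group is $\Phi_N$, with a generator of $\mu_N$ acting by $\gamma$ \cite[Expos\'e IX, \S11]{SGA}. For $\sigma\in\mu_N$, the fixed set $\Pi^\sigma$ is empty or a torsor under $\Phi_N^\sigma$. By Burnside's formula, $\Pi$ has at most $o_N$ orbits.
\end{proof}

To apply the theorem we need the size of $\Phi_N$.

\begin{lemma}\label{lephi}
Let $Y_N\subset Y$ be the subspace fixed by $\gamma^N$. Then
\[
|\Phi_N|\le N^{\dim Y_N}\len_H(Y_N)\prod_{i\,:\,N\alpha_i\notin\bZ}4\sin^2(\pi N\alpha_i).
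\]
\end{lemma}

\begin{proof}
Put $g=\gamma^N$. Write $H_\bQ=V\oplus V'$, where $g$ is unipotent on $V$ and $g-1$ is invertible on $V'$. On $V$ we have $g-1=N\nu$. So $Y_N=\nu(V)$ and $Y_N^\perp=(V\cap\ker\nu)\oplus V'$. The product in the statement is $\det(g-1\mid V')$.

The order of $\Phi_N$ is the index of $(g-1)H$ in $S=H\cap(Y_N\oplus V')$. Let $Z$ be the projection of $H\cap Y_N^\perp$ to $V'$. The lattice $(g-1)H$ meets $V'$ in $(g-1)Z$, and its projection to $Y_N$ is the image of $H/(H\cap Y_N^\perp)$ under $N\nu$. The lattice $S$ meets $Y_N$ in $H\cap Y_N$, and its projection to $V'$ is contained in $Z$. The lemma follows by comparing covolumes.
\end{proof}

\subsection{The count for each type}

\begin{prop}\label{propcount}
The number $c=c_p$ satisfies the following bounds.
\begin{itemize}
\item[$(0)$] If $\alpha=0$ then $c=1$. For the six pairs \eqref{eqsmall}, $c\le1,2,3,1,2,1$ respectively. Moreover $c\le20$ if $\alpha<\frac23$, $c\le28$ if $\alpha\le\frac34$, $c\le48$ if $\alpha\le\frac56$, and $c\le108$ if $\alpha=\frac{11}{12}$.
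\item[$(1^+)$] $c\le k_\alpha n$, where
\[
\begin{array}{c|cccccccc}
\alpha&0&1/6&1/4&1/3&1/2&2/3&3/4&5/6\\ \hline
k_\alpha&1&1&2&3&6&12&20&30
\end{array}
\]
\item[$(1^-)$] $c\le4+6n$ if $\alpha\le\frac23$, and $c\le38+12n$ in all cases.
\item[$(2^+)$] $c\le D$.
\item[$(2^-)$] $c\le2D+6b$.
\end{itemize}
\end{prop}

\begin{proof}
We use Theorem \ref{thmcomp} and Lemma \ref{lephi}. Mostly the estimate $o_N\le|\Phi_N|$ suffices. Twice we need
\begin{equation}\label{eqorbits}
o_N\le\tfrac12\bigl(|\Phi_N|+|\Phi_N^\gamma|\bigr),\qquad\text{where }|\Phi_N^\gamma|=|\Phi_N/(\gamma-1)\Phi_N| .
\end{equation}

\emph{Type $(0)$.} If $\alpha<\frac12$ then $\cN=\{1\}$, and Lemma \ref{lephi} gives the stated values. In general put $L=1/(1-\alpha)$. For $N\in\cN$ we have $\{N\alpha_1\}+\{N\alpha_2\}=1-N/L$. Always $|\Phi_N|\le16$. If $N\ge L/2$ then $|\Phi_N|\le4$, because $\sin\pi x\,\sin\pi y\le\frac12$ for $x,y\ge0$ with $x+y\le\frac12$. Hence
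\[
c\le4\lfloor L\rfloor+12\,\#\{N\ge1:N<L/2\}.
\]
The four bounds follow by taking $L<3$, $L\le4$, $L\le6$ and $L=12$.

\emph{Type $(1^+)$.} Here $\cN$ consists of all $N\le1/(1-\alpha)$. For $\alpha\le\frac13$ only $N=1$ occurs. For $\alpha=\frac12,\frac23,\frac34$, the sum of the $|\Phi_N|$ is at most
\[
(4+2)n,\qquad(3+6+3)n,\qquad(2+8+6+4)n .
\]
For $\alpha=\frac56$ we use \eqref{eqsplit}, with $H_1=\bZ[\zeta_6]$ and $\gamma$ acting by $\zeta_6$. The summand $H_2$ contributes $\bZ/Nn$ to $\Phi_N$, with trivial action. The summand $H_1$ contributes $0$ for $N=1,5,6$. It contributes $\mathbb F_3$, with $\gamma=-1$, for $N=2,4$. It contributes $\mathbb F_4$, with $\gamma$ of order $3$, for $N=3$. Each of these two fields has two orbits. So
\[
\sum_{N=1}^6o_N=(1+2\cdot2+3\cdot2+4\cdot2+5+6)\,n=30n .
\]

\emph{Type $(1^-)$.} The set $\cN$ and the bounds of Lemma \ref{lephi} are as follows.
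\[
\begin{array}{c|l|l}
\alpha&\cN&\text{bounds for }|\Phi_N|\\ \hline
1/2&1,2&4,\ 2n\\
2/3&1,2&4,\ 6n\\
3/4&1,2,4&8,\ 8n,\ 4n\\
5/6&1,2,3,4,6&12,\ 6n,\ 4,\ 12n,\ 6n
\end{array}
\]
This settles the first three rows. In the last row $\det(\gamma-1)=12$. Each $\Phi_N$ is a quotient of a $\gamma$-stable sublattice of $H$, so $|\Phi_N^\gamma|\le12$. By \eqref{eqorbits}, $c\le\frac12(16+24n+60)=38+12n$.

\emph{Type $(2^+)$.} Here $\cN=\{1\}$ and $|\Phi_1|=D$.

\emph{Type $(2^-)$.} Here $\cN=\{1,2\}$ and $|\Phi_1|\le4b$. Put $Y_\bZ=H\cap Y$. Then $\Phi_2=Y_\bZ/2\nu(H)$ has order $4D$. Let $\mathrm{pr}:Y\to Y^+$ be the $\gamma$-equivariant projection. In a suitable basis of $Y_\bZ$, the reflection $\gamma$ is either diagonal or exchanges the two basis vectors. Put $u=2$ in the first case and $u=1$ in the second.

The group $Y_\bZ/(\gamma-1)Y_\bZ$ has torsion subgroup of order $u$. Its free quotient is $\mathrm{pr}(Y_\bZ)$, which contains $H\cap Y^+$ with index $2/u$. By the definition of $b$, we have $\mathrm{pr}(2\nu(H))=2b\,(H\cap Y^+)$. Therefore $|\Phi_2^\gamma|\le u\cdot\frac2u\cdot2b=4b$, and \eqref{eqorbits} gives $o_2\le2D+2b$.
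\end{proof}

\section{The bound on $h^{1,1}$}\label{sec11}

\begin{theorem}\label{thm11}
We have $h^{1,1}(X)\le272$.
\end{theorem}

Call $p$ \emph{exceptional} if it has type $(1^+)$ with $\alpha=\frac56$ and $n=9$. This is the monodromy of $II^*\times I_9$. We first compare $e_p$ with $\delta_p$, which proves the theorem when there is no exceptional point.

\subsection{Numerical estimates}

\begin{lemma}\label{lecost}
If $p$ is not of type $(2^+)$, then $\delta_p\ge r_p$. In type $(2^+)$ we have $r_p=2$ and $\delta_p>1.58$. Consequently:
\begin{itemize}
\item[(i)] a set of points with $\sum r_q\ge3$ has $\sum\delta_q>2.58$;
\item[(ii)] if $r_p=3$, then $\delta_p<19.84$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\alpha\ge\frac13$ then $\delta\ge4\ge r$. If $\alpha=\frac14$ then $\delta\ge3\ge r$. If $\alpha=0$ or $\frac16$ and $\dim Y\le1$, then $r=12\alpha+\dim Y$, and $n$ is an integer when $\dim Y=1$. In type $(2^+)$, $D$ is an integer, so $\delta\ge\sqrt{5/2}$. This proves the first assertions and (i).

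They also show that a set with $\sum r_q\ge5$ has $\sum\delta_q>1+2\cdot1.58=4.16$. If $r_p=3$, this applies to the points $q\ne p$, by Proposition \ref{proppicard}. Now (ii) follows from Theorem \ref{thmheight}.
\end{proof}

\begin{lemma}\label{leslope}
\begin{itemize}
\item[(i)] If $\delta_p\le9$, then $e_p\le4\delta_p$.
\item[(ii)] If $\delta_p\le15$, then $e_p\le11\delta_p$.
\item[(iii)] If $\delta_p>15$ and $p$ is not exceptional, then $e_p+4(24-\delta_p)\le275$.
\end{itemize}
\end{lemma}

\begin{proof}
We go through Proposition \ref{propcount}. For (iii) it is enough, though not necessary, to have $e\le239$.

\emph{Type $(0)$.} We have $e\le\delta$ if $\alpha<\frac12$. In the successive ranges $\frac12\le\alpha<\frac23$, $\frac23\le\alpha\le\frac34$, $\frac34<\alpha\le\frac56$ and $\alpha=\frac{11}{12}$, we have $e\le23,31,51,111$. In the same ranges $\delta\ge6$, $\delta\ge8$, $\delta>9$ and $\delta=11$. This gives (i) and (ii), and (iii) is vacuous.

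\emph{Type $(1^+)$.} If $\alpha=0$ then $e\le n=\delta$. Otherwise $r=3$, $e\le k_\alpha n+2$ and $\delta=12\alpha+n$. Then (i) and (ii) are linear inequalities in $n$. They hold at $n=0$, and at $n=9-12\alpha$ and $n=15-12\alpha$ respectively whenever these values are positive.

We turn to (iii). If $\alpha\le\frac23$, the bound $\delta\le24$ gives $e\le194$. If $\alpha=\frac34$, Lemma \ref{lecost}(ii) gives $n<10.84$, so $e<219$. If $\alpha=\frac56$, it gives $n<9.84$. Since $n$ is an integer and $p$ is not exceptional, $n\le8$, and
\[
e+4(24-\delta)\le26n+58\le266 .
\]

\emph{Type $(1^-)$.} Here $\delta\ge6+n$. If $\delta\le9$, then $\alpha\le\frac23$ and $n\le3$, so $e\le7+6n\le4\delta$. If $\delta\le15$, then $n\le9$, so $e\le41+12n\le11\delta$. In general, either $\alpha\le\frac23$ and $n\le18$, or $n\le15$. In both cases $e\le221$.

\emph{Type $(2^+)$.} Here $e\le D+1=0.4\,\delta^2+1$, with $1.58<\delta\le24$. All three assertions follow.

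\emph{Type $(2^-)$.} Here $r=3$, $\delta=6+\ell$ and $e\le0.8\,\ell^2+7.2\,\ell+2$. This gives (i) and (ii), in which $\ell\le3$ and $\ell\le9$ respectively. By Lemma \ref{lecost}(ii) we have $\ell<13.84$, so
\[
e+4(24-\delta)\le0.8\,\ell^2+3.2\,\ell+74<272 .\qedhere
\]
\end{proof}

\subsection{The exceptional fiber}

\begin{lemma}\label{leexc}
If $p$ is exceptional, then $\rho+\sum_{q\ne p}e_q\le7$.
\end{lemma}

\begin{proof}
We have $\delta_p=19$ and $r_p=3$. Hence
\begin{equation}\label{eqrest}
\sum_{q\ne p}\delta_q\le5,\qquad\sum_{q\ne p}r_q\ge5 .
\end{equation}
With the notation of \eqref{eqsplit}, the invariants of $\gamma_p$ in $\bigwedge^2H_\bQ$ are spanned by $\bigwedge^2H_1$ and $\bigwedge^2H_2$. So $\rho\le2$.

Assume first that $\rho=1$. A point $q\ne p$ has $\alpha_q\le\frac5{12}$, so it has type $(0)$, $(1^+)$ or $(2^+)$. In type $(0)$, $e_q\le\delta_q$. In type $(1^+)$, Proposition \ref{propcount} and $\delta_q\le5$ give $e_q\le\frac65\delta_q$. In type $(2^+)$, we apply Lemma \ref{lecost}(i) to the points other than $p$ and $q$. With \eqref{eqrest} this gives $\delta_q<2.42$, so $D\le2$ and $e_q\le\frac3{\sqrt5}\delta_q$. Altogether $\sum_{q\ne p}e_q\le3\sqrt5<7$, and the sum is at most $6$.

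Assume now that $\rho=2$. Then the generators of $\bigwedge^2H_1$ and $\bigwedge^2H_2$ are invariant under the whole monodromy group, and they have type $(1,1)$. So \eqref{eqsplit} is a decomposition of integral variations of Hodge structure. Thus $A=E_1\times E_2$, where $E_i$ is the generic fiber of a relatively minimal elliptic surface $S_i\to\bP^1$ with a section. By the last assertion of Proposition \ref{propalpha}, both Hodge bundles are $\cO(1)$. Hence both surfaces are rational.

Their fibers at $p$ have types $II^*$ and $I_9$, with nine components each. Since $b_2(S_i)=10$, all their other singular fibers are irreducible, of type $I_1$ or $II$. The Euler numbers of these fibers add up to $2$ on $S_1$ and to $3$ on $S_2$. For the types $I_1$ and $II$, the rank of $\gamma-1$ equals the Euler number, the component group is trivial, and the exponent is at most $\frac16$. So $\sum_{q\ne p}r_q=5$, and Theorem \ref{thmcomp} gives $c_q=1$ for $q\ne p$. Hence $\sum_{q\ne p}e_q=5$.
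\end{proof}

\begin{proof}[Proof of Theorem \ref{thm11}]
Suppose that there is no exceptional point. If $\delta_p\le15$ for all $p$, then $\sum e_p\le11\cdot24=264$ by Lemma \ref{leslope}(ii). If some $\delta_p>15$, the other points satisfy $\sum_{q\ne p}\delta_q\le24-\delta_p<9$. Then $\sum e_q\le275$ by parts (i) and (iii) of the lemma. In both cases Proposition \ref{proppicard} gives $h^{1,1}(X)\le4-7+275=272$.

If $p$ is exceptional, then $e_p\le270-1+3=272$. Proposition \ref{proppicard} and Lemma \ref{leexc} again give $h^{1,1}(X)\le272$.
\end{proof}

\section{The bound on $h^{2,1}$}\label{sec21}

\begin{theorem}\label{thm21}
We have $h^{2,1}(X)\le19$.
\end{theorem}

The singular fibers may carry part of $H^3(X)$. We first remove this contribution by deforming $X$.

\begin{lemma}\label{legeneric}
After replacing $f$ by a general small deformation, $b_3(X)\le\dim H^1(\bP^1,j_*R^2)$.
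\end{lemma}

\begin{proof}
Since $K_X$ is trivial and $H^2(\cO_X)=0$, every deformation of $X$ carries a deformation of $f$ \cite[Theorem 33]{Kol2}. The Kuranishi space of $X$ is smooth, by the Bogomolov--Tian--Todorov theorem. Over a dense open subset of it, the pair formed by $X_u$ and the union $\Sigma_u$ of its singular fibers is topologically locally trivial. There the kernels
\[
W_u=\ker\bigl(H^3(X_u,\bQ)\to H^3(X_u\setminus\Sigma_u,\bQ)\bigr)
\]
form a local system.

The classes in $W_u$ are represented by cycles on $\Sigma_u$, so they are orthogonal to $H^{3,0}(X_u)$. The derivatives of a generator of $H^{3,0}$ span $F^2H^3$ modulo $H^{3,0}$, by the local Torelli theorem. So $W_u$ is orthogonal to $F^2H^3$. Being rational, it is also orthogonal to the conjugate of $F^2H^3$. Hence $W_u=0$. The lemma now follows from \eqref{eqleray} for $k=3$, as $H^0(U,R^3)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm21}]
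We take $f$ as in Lemma \ref{legeneric}. Let $r'_p$ be the rank of $\gamma_p-1$ on $\bigwedge^2H_\bQ$. Then $r'_p\le6-\rho$, and the Euler--Poincar\'e formula gives
\begin{equation}\label{eqb3}
b_3(X)\le\sum_pr'_p-12+2\rho .
\end{equation}
We claim that $r'_p\le2\delta_p$ for all $p$. If $\gamma_p\ne1$ is unipotent, then $r'_p=2$ and $\delta_p\ge1$. If $\alpha_p=\frac16$, then $H_\bQ$ is the sum of two invariant planes on which $\gamma_p$ has determinant $1$. So $r'_p\le4$, while $\delta_p\ge2$. In all other cases with $\gamma_p\ne1$, we have $\alpha_p\ge\frac14$, so $\delta_p\ge3$, while $r'_p\le5$. This proves the claim. If $\rho\le2$, Theorem \ref{thmheight} and \eqref{eqb3} give $b_3(X)\le48-12+4=40$.

Suppose that $\rho\ge3$. The monodromy on $R^2$ is semisimple, so the orthogonal complement of the invariants is a nondegenerate quadratic space of dimension at most $3$. If $\dim Y=1$ at some point, the image of $\nu$ on $\bigwedge^2H_\bQ$ is a totally isotropic plane in this complement, which is impossible. So every unipotent $\gamma_p\ne1$ has $r'_p=2$ and $\delta_p>1.58$. Every non-unipotent $\gamma_p$ has $r'_p\le3$ and $\delta_p\ge2$. Thus $r'_p\le\frac32\delta_p$ for all $p$, and $b_3(X)\le36-12+8=32$.

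In both cases $2h^{2,1}(X)+2\le40$.
\end{proof}

\section{The extremal examples}\label{secex}

\begin{prop}\label{propex}
There is a Calabi--Yau threefold fibered in abelian surfaces with $h^{2,1}=19$, and there is one with $h^{1,1}=272$.
\end{prop}

\begin{proof}
The fiber product of two general rational elliptic surfaces with section is smooth, and has $h^{1,1}=h^{2,1}=19$ \cite{Sch}.

For the second example, take rational elliptic surfaces $S_1$ and $S_2$ with singular fibers $II^*,I_1,I_1$ and $I_9,I_1,I_1,I_1$ \cite{MP}. Identify their bases so that $II^*$ and $I_9$ lie over the same point $p$, and no other singular values coincide. The fiber product $W$ is an anticanonical divisor in $S_1\times S_2$. So $\omega_W\cong\cO_W$ and $H^1(\cO_W)=0$. It is smooth outside the fiber over $p$.

Along that fiber, $W$ has local equations $x=u^av^{a'}$ or $xy=u^av^{a'}$. Here $a,a'$ are the multiplicities of the branches of the fiber $II^*$, with $a'=0$ if there is only one branch. Thus $W$ is toroidal, with the fiber over $p$ as boundary. The boundary has no self-intersections, because its components are products of smooth curves. For $a,a'>0$, the singularity $xy=u^av^{a'}$ is given by the cone over the lattice polygon with vertices $(0,0),(a,0),(0,1),(a',1)$. For $a'=0$ it is given by the cone over a segment of length $a$.

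Perform star subdivisions successively at all lattice points of the resulting polygonal complex, including its vertices. Each step is a projective crepant modification (see \cite{KKMS}). At the end all polygons are triangles with no lattice points other than their vertices, hence unimodular. We obtain a projective crepant resolution $X\to W$. Toric singularities are rational, so $X$ is a Calabi--Yau threefold.

The components of the fiber of $X$ over $p$ correspond to the lattice points. A component of $II^*$ of multiplicity $a$ gives $9$ components in $W$, and $a-1$ exceptional divisors for each of the $9$ nodes of $I_9$. The multiplicities in $II^*$ add up to $30$. So the fiber has $270$ components, and their classes are linearly independent by Zariski's lemma. The pullbacks of the zero sections of $S_1$ and $S_2$ give two more classes, independent on the general fiber. Hence $h^{1,1}(X)\ge272$, and equality holds by Theorem \ref{thm11}.
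\end{proof}

\end{document}
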